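\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{cond}{Conditions}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hh}{\mathcal{H}}

\begin{document}

\begin{center}
{\large\bf A logarithmic gain in the Donnelly--Fefferman bound\\ for negatively curved surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
By a theorem of H.~Donnelly and C.~Fefferman, the doubling exponent and the order of vanishing of a Laplace eigenfunction of frequency $\lambda$ are $O(\lambda)$. This is sharp on the sphere, but much smaller values are expected when the geodesic flow is chaotic. On negatively curved surfaces a gain of almost $(\log\lambda)^{1/4}$ is known along subsequences of density one. For the remaining eigenfunctions only a bound $o(\lambda)$, without a rate, has been available.

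We prove the bound $O(\lambda/\sqrt{\log\lambda})$ for every eigenfunction on every closed negatively curved surface whose metric is analytic or, more generally, of Gevrey class. For analytic metrics it follows that all nodal sets are evenly distributed, up to constant factors, down to the scale $(\log\lambda)^{-1/2}$. The proof combines Gutkin's idea of making the expansion rate uniform with an uncertainty principle of Beurling type.
\end{abstract}

\section{Introduction}

Eigenfunctions of a classically chaotic system are expected to spread over the whole available phase space. The Quantum Ergodicity Theorem confirms this for almost all of them. On negatively curved manifolds two kinds of results apply to every eigenfunction (see \cite{No} for a recent survey). The first are the lower bounds on the entropy of semiclassical measures \cite{An,AN}. They were adapted to non-uniform expansion by B.~Gutkin \cite{Gu} for one-dimensional maps and by G.~Rivi\`ere \cite{Ri} for surfaces. The second is the theorem of S.~Dyatlov, L.~Jin and S.~Nonnenmacher \cite{DJ,DJN}: on a surface, each fixed open set carries a positive share of the mass of every eigenfunction.

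These results concern fixed scales. How small an eigenfunction $\psi$, $-\Delta\psi=\lambda^2\psi$, can be at arbitrary scales is measured by its \emph{doubling exponent}
\[
\beta(\psi)=\sup_{x,\ \varrho>0}\ \log\frac{\sup_{B(x,2\varrho)}|\psi|}{\sup_{B(x,\varrho)}|\psi|}.
\]
Letting $\varrho\to0$ shows that $\psi$ vanishes nowhere to an order higher than $\beta(\psi)/\log2$. Donnelly and Fefferman \cite{DF} proved that $\beta(\psi)=O(\lambda)$ on any closed manifold. The highest weight spherical harmonics attain this bound. They do so by avoiding a whole region bounded by a caustic, which should be impossible for a chaotic flow. The question is therefore whether negative curvature forces a quantitative improvement for \emph{all} eigenfunctions.

Two partial answers are known for surfaces. Using quantum ergodicity at logarithmic scales \cite{Ha,HR}, H.~Hezari \cite{He} bounded the order of vanishing by $O(\lambda(\log\lambda)^{-1/4+\varepsilon})$ along a subsequence of density one. This averaging argument says nothing about the exceptional eigenfunctions. For the full sequence, the theorem of \cite{DJN} can be inserted into the same argument, and it gives $o(\lambda)$ with no rate. It rests on the fractal uncertainty principle \cite{BD}, whose known exponent deteriorates extremely fast as the open set shrinks \cite{JZ}. We are not aware of any rate for the full sequence, even in constant curvature.

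There is also a limit to what can be expected at present. On a surface, vanishing to order $k$ at a given point imposes at most $2k-1$ linear conditions on an eigenspace (see e.g.\ \cite{Bes}). Any bound $o(\lambda/\log\lambda)$ would thus improve the estimate $O(\lambda/\log\lambda)$ on the multiplicities, which goes back to P.~B\'erard \cite{Be}. The realistic goal is to gain a power of $\log\lambda$, and this is what we do here.

\section{Model and statement of the main results}

Let $M$ be a closed connected Riemannian surface, and let $\psi$ be a real eigenfunction,
\[
-\Delta\psi=\lambda^2\psi,\qquad \|\psi\|_{L^2(M)}=1,\qquad \lambda\ge2 .
\]

\begin{cond}\rm We consider surfaces with the following two properties.
\begin{itemize}
\item The curvature is everywhere negative. No pinching is assumed.
\item The metric is of Gevrey class: for some $\vartheta\ge1$, its coefficients in the charts of a Gevrey atlas satisfy $|\partial^\alpha g_{ij}|\le C^{|\alpha|+1}(\alpha!)^{\vartheta}$.
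\end{itemize}
\end{cond}

The case $\vartheta=1$ is that of analytic metrics, and it includes all hyperbolic surfaces. For comparison we first record the general bound.

\begin{theor}[\cite{DF}]
On every closed Riemannian manifold, $\beta(\psi)\le C\lambda$.
\end{theor}

Our first result says that no eigenfunction can be exponentially small on a ball of logarithmic size.

\begin{theor}\label{th:mass}
Let $M$ satisfy Conditions 1. For every $\varepsilon>0$ there are $A$ and $\lambda_0$ such that, for all eigenfunctions with $\lambda\ge\lambda_0$ and all $o\in M$,
\begin{equation}\label{mass}
\|\psi\|_{L^2(B(o,r))}\ge \exp(-\lambda^{\varepsilon}),\qquad r=\frac{A}{\sqrt{\log\lambda}} .
\end{equation}
\end{theor}

From this we obtain the main result.

\begin{theor}\label{th:main}
Let $M$ satisfy Conditions 1. Then every eigenfunction satisfies
\begin{equation}\label{main}
\beta(\psi)\le \frac{C\lambda}{\sqrt{\log\lambda}},
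\end{equation}
with $C$ depending only on $M$. In particular, the order of vanishing of $\psi$ at any point is $O(\lambda/\sqrt{\log\lambda})$.
\end{theor}

Besides removing the exceptional subsequence in \cite{He}, this doubles the exponent of the logarithm. There is also a consequence for nodal sets.

\begin{cor}\label{cor:nodal}
Let $M$ be analytic and negatively curved. There is a constant $C$ such that, for all eigenfunctions with $\lambda$ large, all $x\in M$ and all $C/\sqrt{\log\lambda}\le\varrho\le1/C$,
\[
C^{-1}\lambda\varrho^2\le \operatorname{length}\big(\{\psi=0\}\cap B(x,\varrho)\big)\le C\lambda\varrho^2 .
\]
\end{cor}

\subsection*{General idea}

Put $h=1/\lambda$ and suppose that (\ref{mass}) fails. Near any point of the phase space, and in units of $\sqrt h$, the eigenfunction is described by a function $F$ of one variable. Its position is the unstable coordinate and its frequency is the stable one. Orbits which enter $B(o,r)$ in the future produce holes in the support of $F$. Orbits which entered it in the past produce holes in the support of $\widehat F$. This picture is the one of \cite{DJ,DJN}.

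The time needed to carry a hole from the scale $\sqrt h$ to the unit scale depends on the orbit, so no single Ehrenfest time is adequate. We use the remedy introduced in \cite{Gu}, and carried over to flows in \cite{Ri,DJN}: pass to a tower in which the expansion is uniform, and apply the uncertainty principle there. In the time of the tower all scales are alike, and each of about $\log\lambda$ successive scales has a hole of relative size $r$.

In place of the entropic uncertainty principle of \cite{Gu} we use a quantitative form of Beurling's gap theorem \cite[Ch.~VII]{Ko}. Each hole contributes $r^2$ to a logarithmic integral, and a hole on one side grows once the contributions from the other side add up to a large constant. By enlarging the holes of $F$ and $\widehat F$ in turn, we show that $r^2\log\lambda\gg1$ makes $F$ negligible near the origin. As the point was arbitrary, this contradicts $\|\psi\|=1$.

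\medskip
The rest of the paper follows this scheme. Section 3 describes the evolution of wave packets, with the proof deferred to the appendix. Section 4 deals with the classical tower, and Section 5 transfers its holes to the eigenfunction. The uncertainty principle is proved in Section 6 and the main results in Section 7. Section 8 discusses what remains open.

\medskip
\noindent{\bf Notation.} It suffices to prove Theorem \ref{th:mass} for $\varepsilon$ small in terms of $M$. We put
\[
L=\log\lambda,\qquad N=\lfloor\lambda^\varepsilon\rfloor,\qquad K=N^{1/3},
\]
and always take $\lambda$ large. The constants $C,c>0$ depend only on $M$ and may change from line to line. We use the standard bounds $\|\psi\|_{C^2}\le\lambda^{C}$.

\section{Quantum evolution of wave packets}

Fix a unit covector $z_0$ on the universal cover $\widetilde M$, and let $x=(x_1,x_2)$ be Fermi coordinates along its geodesic. Since the curvature is negative, they are global. In these coordinates
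\[
g=G(x)^2dx_1^2+dx_2^2,\qquad G=1+O(x_2^2),\qquad z_0=(0,0;1,0).
\]
All orbits used below stay in a strip $|x_2|\le Y$, where $Y$ depends only on $M$ and is fixed in Lemma \ref{lem:tower}. On the strip $|x_2|\le Y+2$ the functions $G^{\pm1/2}$ satisfy Gevrey bounds which do not depend on $z_0$. This follows from the compactness of $S^*M$ and the Gevrey dependence of solutions of ordinary differential equations on their data \cite{Kom}.

With $D=-i\partial$, consider the operator
\[
P=-\tfrac{h^2}2\,G^{1/2}\Delta\, G^{-1/2}=\tfrac12\, hD_1G^{-2}hD_1+\tfrac12(hD_2)^2+h^2V(x),
\]
which is symmetric in $L^2(dx)$. Outside $|x_2|\le Y+2$ we modify $G^{-2}$ and $V$ so that they are smooth with bounded derivatives. Let $p=\frac12(G^{-2}\xi_1^2+\xi_2^2)$, and let $\Phi^t$ be its Hamiltonian flow, that is, the geodesic flow. We lift $\psi$ to $\widetilde M$ and set
\[
u=\chi(x_2)\,G^{1/2}\psi ,
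\]
where $\chi=1$ on $[-Y-1,Y+1]$ and $\chi$ is supported in $(-Y-2,Y+2)$. Then $u$ and $(P-\frac12)u$ are bounded by $\lambda^C$, and $(P-\frac12)u$ is supported in $|x_2|\ge Y+1$.

For $z=(y,\xi)\in\R^4$ define a unitary operator by
\[
(W_z\phi)(x)=h^{-1/2}e^{i\xi\cdot(x-y)/h}\,\phi\big((x-y)/\sqrt h\big).
\]
For a symplectic matrix $S$ let $M_S$ be its metaplectic operator, and let $g_0(X)=\pi^{-1/2}e^{-|X|^2/2}$. The \emph{amplitude} of $u$ on the wave packet with centre $z$ and shape $S$ is
\[
\A(z,S)=|\langle u,W_zM_Sg_0\rangle|,\qquad \A(z)=\A(z,\mathrm{Id}).
\]

\begin{prop}\label{pr:prop}
Let $N^\vartheta\le\lambda^{1/40}$ and $|T|\le L^2$. Put $z_t=\Phi^t(z)$ and $S_t=D\Phi^t(z)S$. Suppose that $p(z)\le1$ and that, for $t$ between $0$ and $T$, the point $z_t$ lies over $|x_2|\le Y$ and $\|S_t\|\le\lambda^{1/40}$. Then
\[
\A(z,S)\le\lambda^C\Big(e^{-N}+\sup\big\{\A(z'):\ |z'-z_T|\le C\|S_T\|\sqrt{hN}\big\}\Big).
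\]
\end{prop}

This is a version of the exponentially accurate propagation of coherent states \cite{CR,HJ}. A proof is given in the appendix. It is the only place where the Gevrey condition enters.

\section{Classical towers}

For a unit covector $z$ let $U(z)$ be the geodesic curvature of the unstable horocycle through $z$. The function $U$ is H\"older continuous and lies between two positive constants. The \emph{clock} of the orbit of $z$ is
\[
\tau_z(t)=\int_0^tU(\Phi^sz)\,ds .
\]
The flow parametrized by $\tau$ expands every unstable horocycle at the same rate $1$. It is the continuous counterpart of the tower map of \cite{Gu}. We use the following standard facts about Anosov geodesic flows (see e.g.\ \cite{KH}). Norms of derivatives may be computed in Fermi coordinates as long as the orbit stays in the strip.

\begin{itemize}
\item[(T1)] For $t\ge0$, the derivative $D\Phi^t(z)$ multiplies the length element of the unstable horocycle by $e^{\tau_z(t)}$, and contracts stable vectors by a factor comparable to $e^{-\tau_z(t)}$. Moreover, $\|D\Phi^t(z)\|\le C(1+t)e^{\tau_z(t)}$.
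\item[(T2)] If the image of an unstable arc at time $t$ has length at most $R$, then the clocks $\tau_z(t)$ of its points differ by at most a constant depending only on $R$ and $M$.
\item[(T3)] The strong unstable manifolds are curves with uniformly bounded curvature.
\end{itemize}

The matrix $D\Phi^t(z_0)$ is the direct sum of a shear in the longitudinal plane $(x_1,\xi_1)$ and of the Jacobi matrix in the transversal plane $(x_2,\xi_2)$. In the latter plane let $e^u=(1,U(z_0))$, and let $e^s$ be the stable vector with $\det(e^u,e^s)=1$. Let $E$ be the symplectic matrix which is the identity on the longitudinal plane and has columns $e^u,e^s$ on the transversal one. It ranges over a compact set as $z_0$ varies.

Let $z(\alpha)$ be the point of the strong unstable manifold of $z_0$ at signed horocyclic distance $\alpha$ from $z_0$. By (T3),
\begin{equation}\label{leaf}
z(\alpha)=z_0+\alpha e^u+O(\alpha^2).
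\end{equation}
The next lemma produces a hole of the same relative size at every scale.

\begin{lemm}\label{lem:tower}
There are constants $Y,C,c$, depending only on $M$, with the following property. Let $o\in M$, $0<r<1$, and let $I\subset[-4\omega,4\omega]$ be an interval of length $\omega\le1/10$. Then there are $\alpha_*\in I$, a time $t_*>0$ and a lift $\tilde o$ of $o$ such that:
\begin{itemize}
\item[\rm(i)] $C^{-1}\le\omega\, e^{\tau_{z(\alpha)}(t_*)}\le C$ for $|\alpha|\le5\omega$;
\item[\rm(ii)] $\Phi^tz(\alpha)$ lies over $|x_2|\le Y-1$ for $|\alpha|\le5\omega$ and $0\le t\le t_*$;
\item[\rm(iii)] $\Phi^{t_*}z(\alpha)$ lies over $B(\tilde o,r/4)$ for $|\alpha-\alpha_*|\le cr\omega$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $t_0$ be the time at which the image of $z([-5\omega,5\omega])$ has length $1$. By (T1) and (T2), the image of $z(I)$ then has length at least $c$. Follow the geodesic through the midpoint of this image for a further time $T_0$, and call the resulting point $y\in\widetilde M$. Let $d$ be the diameter of $M$.

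Suppose that the geodesic of an endpoint of $I$ comes within distance $d$ of $y$. The time $t$ is a Busemann function, hence $1$-Lipschitz, so at time $t_0+T_0$ this geodesic is within distance $2d$ of $y$. By compactness, the horocyclic arc joining two points at distance at most $2d$ has length at most $C$. On the other hand, this arc has length at least $\frac c2e^{T_0\min U}$. We fix $T_0>d$, depending only on $M$, so large that this is impossible.

Since $(\alpha,t)$ are global coordinates on $\widetilde M$, the closed ball of radius $d$ about $y$ is now swept out by the geodesics of $z(I)$. This ball contains a lift $\tilde o$. Thus $\Phi^{t_*}z(\alpha_*)$ lies over $\tilde o$ for some $\alpha_*\in I$ and $|t_*-t_0-T_0|\le d$. The image of $z([-5\omega,5\omega])$ has length between $1$ and $C$ at time $t_*$, and is shorter at earlier times. This gives (ii), and (T1) and (T2) give (i) and (iii).
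\end{proof}

The same statements hold for the stable manifold and the reversed flow.

\section{Holes in the eigenfunction}

In this section we assume that
\begin{equation}\label{small}
\|\psi\|_{L^2(B(o,r))}\le e^{-N},\qquad r=A/\sqrt L,
\end{equation}
for a fixed $A\ge1$. Call a point \emph{close to} $z_0$ if it has the form
\[
z=z_0+\sqrt h\,(\zeta+a_0e^u+b_0e^s),\qquad |\zeta|\le2K,\quad |a_0|,|b_0|\le L,
\]
where $\zeta$ lies in the longitudinal plane. Let $S_\pm$ be the product of $E$ and of the matrix which equals $\operatorname{diag}(K^{\mp2},K^{\pm2})$ on the transversal plane and the identity on the longitudinal one. A packet of shape $S_+$ is narrow in the unstable direction, and one of shape $S_-$ is narrow in the stable direction.

\begin{prop}\label{pr:holes}
Assume (\ref{small}), and let $z$ be close to $z_0$. For every $w\in[L,K]$ there are $a_w,b_w\in[w,2w]$ such that
\begin{align*}
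\A(z+\sqrt h\,a\,e^u,S_+)&\le e^{-N/2}\qquad\text{for }|a-a_w|\le crw,\\
\A(z+\sqrt h\,b\,e^s,S_-)&\le e^{-N/2}\qquad\text{for }|b-b_w|\le crw.
\end{align*}
\end{prop}

\begin{proof}
We prove the first estimate. The second is obtained by reversing time. Apply Lemma \ref{lem:tower} with $\omega=\sqrt h\,w$ and $I=\sqrt h\,[a_0+w,a_0+2w]$, and write $\alpha_*=\sqrt h(a_0+a_w)$. Let $|a-a_w|\le crw$, and put
\[
z'=z+\sqrt h\,a\,e^u,\qquad z_*(t)=\Phi^tz\big(\sqrt h(a_0+a)\big).
\]
Let $\tau_*$ be the clock of the orbit $z_*(t)$. We propagate the packet in two stages.

\smallskip
\noindent\emph{Until the packet is round.} Define $t_1$ by $\tau_{z_0}(t_1)=2\log K$. Then $t_1\le C\log K$, so up to this time the first two derivatives of the flow are bounded by $K^C$. As $|z'-z_0|\le CK\sqrt h$,
\[
D\Phi^t(z')S_+=D\Phi^t(z_0)S_++O(\sqrt h\,K^C),\qquad 0\le t\le t_1.
\]
We take $\varepsilon$ so small that the powers $K^C$ occurring here, and $N^\vartheta$, are at most $\lambda^{1/50}$. By (T1), the matrix above has norm $O(K^2)$ for $t\le t_1$ and norm $O(L)$ for $t=t_1$. Linearizing at $z_0$ and using (\ref{leaf}), we also get
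\[
\Phi^{t_1}(z')-z_*(t_1)=\sqrt h\,D\Phi^{t_1}(z_0)(\zeta+b_0e^s)+O(hK^C)=O(\sqrt h\,KL).
\]
Put $\delta=L^2\sqrt{hN}=L^2K^{3/2}\sqrt h$. Proposition \ref{pr:prop} gives
\begin{equation}\label{stage1}
\A(z',S_+)\le\lambda^C\Big(e^{-N}+\sup_{|y-z_*(t_1)|\le\delta}\A(y)\Big).
\end{equation}

\noindent\emph{Until it reaches the ball.} By Lemma \ref{lem:tower}(i) we have $t_1<t_*\le CL$. Together with (T2), the same statement gives
\begin{equation}\label{budget}
e^{\tau_*(t_*)-\tau_*(t_1)}\le \frac{C}{\sqrt h\,wK^2}.
\end{equation}
Divide $[t_1,t_*]$ into steps $t_1=s_0<\dots<s_m=t_*$ of equal length between $1/2$ and $1$. Consider any sequence $y_0,\dots,y_m$ with
\begin{equation}\label{pseudo}
|y_0-z_*(s_0)|\le\delta,\qquad |y_{k+1}-\Phi^{s_{k+1}-s_k}(y_k)|\le\delta .
\end{equation}
Put $d_k=|y_k-z_*(s_k)|$ and $J_k=e^{\tau_*(s_k)-\tau_*(s_0)}$. As long as the earlier $d_j$ are small, linearization along $z_*$ and (T1) give
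\[
d_k\le CL\Big(J_k\delta+\sum_{j<k}\frac{J_k}{J_j}\,(\delta+d_j^2)\Big).
\]
The numbers $J_j$ grow at least geometrically. Hence, if $d_j\le C_1L\delta J_j$ for $j<k$, then
\[
d_k\le CL\delta J_k+CL(C_1L\delta J_k)^2.
\]
By (\ref{budget}), $\delta J_k\le L^2K^{-1/2}$. For $C_1$ large it follows by induction that
\[
d_k\le C_1L\delta J_k\le C_1L^3K^{-1/2}=o(r)\qquad\text{for all }k.
\]
By Lemma \ref{lem:tower}(ii) and (iii), every sequence (\ref{pseudo}) therefore stays over the strip and ends over $B(\tilde o,r/2)$. From (\ref{small}) and the decay of the Gaussian outside $B(\tilde o,r)$ we obtain
\[
\A(y_m)\le\lambda^C\big(e^{-N}+e^{-cr^2/h}\big)\le\lambda^Ce^{-N}.
\]

Finally, apply Proposition \ref{pr:prop} with $S=\mathrm{Id}$ on each of the $m\le CL$ steps. It bounds $\A(y_k)$ by $\lambda^C(e^{-N}+\sup\A(y_{k+1}))$, the supremum being over the points allowed by (\ref{pseudo}). With (\ref{stage1}) this yields $\A(z',S_+)\le e^{CL^2}e^{-N}\le e^{-N/2}$.
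\end{proof}

\section{Uncertainty principle for functions with holes}

This section is independent of the geometry, and its constants are absolute. We write $\widehat F(\xi)=(2\pi)^{-1/2}\int F(x)e^{-ix\xi}dx$, and denote by $\Gamma_s$ the centred Gaussian probability density of variance $s$. We say that $F$ has a \emph{hole of size $\rho$ at scale $w$ and level $Q$} if $|F|\le e^{-Q}$ on an interval $[a-\rho w,a+\rho w]$ with $w\le|a|\le2w$. All scales $w$ are powers of $4$.

\subsection{Enlarging one hole}

\begin{lemm}\label{lem:step}
There is a constant $C_0$ with the following property. Let $0<\rho\le1/4$, $\rho^2\log K\ge C_0$ and $\|F\|_1,\|\widehat F\|_1\le1$. Suppose that $\widehat F$ has a hole of size $\rho$ and level $K^2$ at each scale in $[K^{1/2},K]$. If $1\le\ell\le K^{1/10}$ and $|F|\le e^{-K^2}$ on $[a-\ell,a+\ell]$, then
\[
|F*\Gamma_s|\le e^{-K^{1/5}}\quad\text{on }[a-100\ell,a+100\ell],\qquad\text{where } s=K^{-3/10}.
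\]
\end{lemm}

\begin{proof}
Taking $C_0$ large makes $K$ large. We may assume $a=0$. The function
\[
\Psi(p)=\int_0^\infty F(x)e^{-px}dx
\]
is holomorphic and bounded by $1$ in $\operatorname{Re}p>0$.

\smallskip
\noindent\emph{$\Psi$ is small opposite each hole.} Let $[b-d,b+d]$, with $d=\rho w$, be the hole of $\widehat F$ at scale $w$. Then $K^{2/5}\le d\le K$. Put $\theta=1_{x>0}*\Gamma_{\ell/d}$ and $p=1+it$, where $|t-b|\le d/2$. For $|x|\ge\ell$,
\[
|e^{-px}|\,|\theta(x)-1_{x>0}|\le e^{|x|-dx^2/2\ell}\le e^{-\ell d/4}.
\]
Using the bound on $F$ for $|x|\le\ell$, we get
\[
\Big|\Psi(p)-\int F(x)\theta(x)e^{-px}dx\Big|\le e^{-\ell d/4}+2\ell e^{\ell-K^2}.
\]
For $\operatorname{Re}q>0$ one has $\int\theta(x)e^{-qx}dx=q^{-1}e^{\ell q^2/2d}$. By Fourier inversion, and since $\ell\le d$,
\[
\Big|\int F\theta e^{-px}dx\Big|\le\int|\widehat F(\xi)|\,e^{-\ell(t-\xi)^2/2d}\,d\xi\le 2d\,e^{-K^2}+e^{-\ell d/8}.
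\]
As $K^{2/5}\le\ell d\le K^{11/10}$, we conclude that
\begin{equation}\label{opposite}
|\Psi(1+it)|\le e^{-\ell d/10}\qquad\text{for }|t-b|\le d/2 .
\end{equation}

\noindent\emph{The logarithmic integral.} The Poisson inequality in the half-plane $\operatorname{Re}p>1$ reads
\[
\log|\Psi(1+y+it)|\le\frac1\pi\int\frac{y\,\log|\Psi(1+it')|}{y^2+(t-t')^2}\,dt' ,
\]
and the integrand is nonpositive. The intervals in (\ref{opposite}) are disjoint, and there are at least $\frac13\log K$ of them. Let $0<y\le K^{1/2}$ and $|t|\le K^{1/2}$. On the interval of scale $w$ the denominator is at most $11w^2$, so this interval contributes at most $-\ell\rho^2y/400$. With $R=200\ell$ and $C_0$ large,
\begin{equation}\label{decay}
|\Psi(1+y+it)|\le e^{-Ry},\qquad 0<y\le K^{1/2},\quad |t|\le K^{1/2}.
\end{equation}

\noindent\emph{Inversion.} Take $y=R/4s$, so that $50K^{3/10}\le y\le 50K^{2/5}$. Then
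\[
\big((F1_{x>0})*\Gamma_s\big)(x)=\frac1{2\pi}\int\Psi(p)\,e^{px+sp^2/2}\,dt,\qquad p=1+y+it .
\]
Let $|x|\le R/2$. Since $1+y\le1.1\,y$, we have $|e^{px+sp^2/2}|\le e^{3Ry/4-st^2/2}$. By (\ref{decay}), the range $|t|\le K^{1/2}$ contributes at most $s^{-1/2}e^{-Ry/4}$, and $Ry/4\ge K^{3/10}$. In the range $|t|>K^{1/2}$ we use $|\Psi|\le1$, $Ry\le10^4K^{1/2}$ and $st^2\ge K^{7/10}$. The total is less than $\frac12e^{-K^{1/5}}$. The hypotheses are invariant under $x\to-x$, so the same bound holds for $F1_{x<0}$.
\end{proof}

\subsection{Enlarging all holes}

A hole of size $\rho$ must be enlarged about $\log(1/\rho)$ times before it covers the origin. Repeated use of the original holes of $\widehat F$ would therefore cost an extra factor $\log\log\lambda$. We avoid this by alternating between $F$ and $\widehat F$, which makes each step cheaper than the preceding one.

\begin{prop}\label{pr:up}
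Let $\rho=10^{-n}/4$ with $n\ge1$ an integer, and let $L$ be large. Suppose that
\begin{equation}\label{params}
L\ge\rho^{-2},\qquad \rho^2\log K\ge C_0,\qquad \rho\log K\ge5\log L .
\end{equation}
Let $\|F\|_1,\|\widehat F\|_1\le1$, and suppose that both $F$ and $\widehat F$ have holes of size $\rho$ and level $K^2$ at each scale in $[L,K]$. Then
\[
\Big|\int F(x)e^{-x^2/2}dx\Big|\le e^{-L^2/20}.
\]
\end{prop}

\begin{proof}
Put
\[
\rho_j=10^j\rho,\qquad K_j=K^{10^{-j}},\qquad s_j=K_j^{-3/10}.
\]
Then $\rho_n=1/4$ and $\rho_j^2\log K_j\ge C_0$ for $j\ge0$. Also $\log K_{n+1}=\frac25\rho\log K$, so $K_{n+1}\ge L^2$. Define $F_0=F$ and $\widehat{F_{j+1}}=F_j*\Gamma_{s_j}$. Equivalently,
\begin{equation}\label{swap}
F_{j+1}(x)=\widehat{F_j}(-x)\,e^{-s_jx^2/2}.
\end{equation}
All $F_j$ and $\widehat{F_j}$ have $L^1$-norm at most $1$.

We claim that, for $0\le j\le n+1$ and each scale in $[L,K_j]$, the function $F_j$ has a hole of size $\rho_{j-1}$ and $\widehat{F_j}$ has a hole of size $\rho_j$, both of level $K_j^2$. For $j=0$ this follows from the hypothesis. Assume it for some $j\le n$. The statement on $F_{j+1}$ follows from (\ref{swap}). For $\widehat{F_{j+1}}$, let $w\in[L,K_{j+1}]$ and apply Lemma \ref{lem:step} to $F_j$, with $K_j$, $\rho_j$ and $\ell=\rho_{j-1}w$. Here $1\le\ell\le K_j^{1/10}$ and $K_j^{1/2}\ge L$, as required. The hole obtained has size $100\rho_{j-1}=\rho_{j+1}$ and level $K_j^{1/5}=K_{j+1}^2$. This proves the claim.

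Since $\rho_{n+1}=5/2$, the hole of $\widehat{F_{n+1}}$ at a scale $w\in[L,4L]$ contains $[-L/2,L/2]$. Put $I_j(\alpha)=\int F_j(x)e^{-\alpha x^2/2}dx$. By Parseval's identity, for $\alpha\in[0.9,1.1]$,
\[
|I_{n+1}(\alpha)|=\alpha^{-1/2}\Big|\int\widehat{F_{n+1}}(\xi)e^{-\xi^2/2\alpha}d\xi\Big|\le C\big(e^{-K_{n+1}^2}+e^{-L^2/9}\big).
\]
In the same way, (\ref{swap}) gives $I_j(\alpha)=\alpha^{-1/2}I_{j+1}(\alpha^{-1}-s_j)$. Start from $\alpha_0=1$ and put $\alpha_{j+1}=\alpha_j^{-1}-s_j$. The $s_j$ at least double at each step, and $s_n\le1/L$. Hence $|\log\alpha_{j+1}|\le Cs_j$ and $\sum_j|\log\alpha_j|\le C/L$. It follows that $|I_0(1)|\le2|I_{n+1}(\alpha_{n+1})|\le e^{-L^2/20}$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{th:mass}}

Suppose that (\ref{mass}) fails, so that (\ref{small}) holds. We first show that, if $A$ is large enough, then for every $z_0$
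\begin{equation}\label{negligible}
\A(z,E)\le\lambda^Ce^{-L^2/20}\qquad\text{for all $z$ close to $z_0$}.
\end{equation}

Let $\gamma(X)=\pi^{-1/4}e^{-X^2/2}$, and define $f\in L^2(\R)$ by
\[
\langle f,\phi\rangle=\langle u,W_zM_E(\gamma\otimes\phi)\rangle .
\]
Since $u$ is bounded by $\lambda^C$ and supported in a strip, $\|f\|_2\le\lambda^C$. Up to a phase, the pairing of $f$ with the normalized Gaussian of width $K^{-2}$ centred at $a$ is $\A(z+\sqrt h\,ae^u,S_+)$. The pairing of $\widehat f$ with such a Gaussian centred at $b$ is $\A(z+\sqrt h\,be^s,S_-)$.

Let $H=\frac12(D^2+X^2)$ and $\tanh\kappa=K^{-4}$, and put $F=e^{-\kappa H}f$. Then $\widehat F=e^{-\kappa H}\widehat f$, and $\|F\|_1,\|\widehat F\|_1\le C\kappa^{-1/2}\|f\|_2\le\lambda^C$. By Mehler's formula,
\[
F(a)=\frac{e^{-a^2\tanh\kappa/2}}{\sqrt{2\pi\sinh\kappa}}\int f(X)\exp\Big(-\frac{K^4}2\Big(X-\frac a{\cosh\kappa}\Big)^2\Big)dX ,
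\]
and the same formula relates $\widehat F$ to $\widehat f$. For $|a|\le3K$ the point $a/\cosh\kappa$ differs from $a$ by $O(K^{-7})$. Recall that $N=K^3$. Proposition \ref{pr:holes} thus shows that $F$ and $\widehat F$ have holes of size $cr/2$ and level $K^2$ at each scale in $[L,K]$.

Choose $\rho=10^{-n}/4$ with $cr/20\le\rho\le cr/2$. Since $\log K\sim\varepsilon L/3$ and $r=A/\sqrt L$, the conditions (\ref{params}) hold once $A$ is large in terms of $M$ and $\varepsilon$, and $\lambda$ is large. Apply Proposition \ref{pr:up} to $\lambda^{-C}F$. As $\langle F,\gamma\rangle=e^{-\kappa/2}\langle f,\gamma\rangle$ and $|\langle f,\gamma\rangle|=\A(z,E)$, this proves (\ref{negligible}).

It remains to exhibit a packet which violates (\ref{negligible}). Take a point where $|\psi|$ is maximal, so that $|\psi|\ge c$ there. Let $y$ be normal coordinates at this point, and let $\chi_0$ be a cutoff to a small ball which equals $1$ near $y=0$. Put
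\[
m(\xi)=\int\psi(y)\chi_0(y)\,e^{-|y|^2/2h-i\xi\cdot y/h}\,dy,\qquad\text{so that}\quad\psi(0)=\frac1{(2\pi h)^2}\int m(\xi)\,d\xi .
\]
Where $\big||\xi|-1\big|\ge K\sqrt h$, the operator $h^2\Delta+1$ is elliptic, and each integration by parts with it gains a factor $K^{-1}$. Hence $m(\xi)=O(h^{10}\langle\xi\rangle^{-10})$ in this region. There is therefore a $\xi$ with
\begin{equation}\label{large}
\big||\xi|-1\big|\le K\sqrt h,\qquad |m(\xi)|\ge ch^2 .
\end{equation}

Let $z_0$ be a lift of the unit covector in the direction of $\xi$, and rotate the coordinates $y$ so that this is the first axis. The Fermi coordinates of $z_0$ satisfy $y=x+O(|x|^3)$. Substituting $x=\sqrt hX$ and expanding in powers of $\sqrt h$, we find
\[
m(\xi)=\sqrt h\,\langle u,W_{z_1}(qg_0)\rangle+O(h^{10}),\qquad z_1=(0,0;|\xi|,0),
\]
where $q$ is a polynomial with bounded degree and bounded coefficients. Expand $W_{z_1}(qg_0)$ in the packets $W_zM_Eg_0$. The coefficients are $O(e^{-c|z-z_1|^2/h})$. Points $z$ which are not close to $z_0$ satisfy $|z-z_1|\ge cL\sqrt h$, so they contribute at most $\lambda^Ce^{-cL^2}$. The other points contribute at most $\lambda^Ce^{-L^2/20}$ by (\ref{negligible}). Thus $m(\xi)=O(h^{10})$, which contradicts (\ref{large}). \qed

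\subsection{Proof of Theorem \ref{th:main}}

The passage from a lower bound on small balls to a doubling estimate is the same as in \cite{He}. Only finitely many eigenvalues lie below any given bound, so by Theorem 1 we may assume that $\lambda$ is large. Take $r$ from Theorem \ref{th:mass} with $\varepsilon=1/2$. Then
\begin{equation}\label{sup}
e^{-\sqrt\lambda}\le\sup_{B(x,\varrho)}|\psi|\le\lambda^C\qquad\text{for all }x\in M,\ \varrho\ge r .
\end{equation}
For $\varrho\ge r$ the quotient defining $\beta(\psi)$ is thus at most $\lambda^Ce^{\sqrt\lambda}$.

For $\varrho<r$ consider the harmonic function $v(x,t)=e^{\lambda t}\psi(x)$ on $M\times\R$. Let $\mathcal N(\varrho)$ be the logarithm of the ratio of the suprema of $|v|$ over the balls of radii $2\varrho$ and $\varrho$ about $(x,0)$. This quantity is almost monotone \cite{GL}, \cite[Lemma 1.3]{Lo}: there are $C,\varrho_0$, depending only on $M$, such that
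\[
\mathcal N(\varrho)\le C\mathcal N(\varrho')+C\qquad\text{for }4\varrho\le\varrho'\le\varrho_0 .
\]
By (\ref{sup}), $\mathcal N(4r)\le8\lambda r+\sqrt\lambda+CL\le C\lambda r$. Therefore
\[
\log\frac{\sup_{B(x,2\varrho)}|\psi|}{\sup_{B(x,\varrho)}|\psi|}\le\mathcal N(\varrho)+\lambda\varrho\le C\lambda r ,
\]
which is (\ref{main}). \qed

\subsection{Proof of Corollary \ref{cor:nodal}}

The lower bound holds on every surface, because each disc of radius $C/\lambda$ contains nodal length at least $c/\lambda$ \cite{Br}. For the upper bound we use the following estimate from \cite[\S6]{DF}. If $\phi$ is holomorphic in the ball of radius $2$ in $\mathbb C^2$, real at real points, and $\sup|\phi|\le e^{R}|\phi(0)|$ with $R\ge1$ and $\phi(0)\ne0$, then its real zeros in the ball of radius $1/20$ have length at most $CR$.

By (\ref{sup}), each ball $B(x,r)$ contains a point $y$ with $|\psi(y)|\ge e^{-\sqrt\lambda}$. Interior analytic estimates for the harmonic function $v$ show that $\psi$ extends holomorphically to the complex ball of radius $200r$ about $y$, where it is bounded by $\lambda^Ce^{C\lambda r}$. After rescaling, the quoted estimate applies with $R=C\lambda r$. It shows that the nodal length in $B(x,r)$ is at most $C\lambda r^2$. It remains to cover $B(x,\varrho)$ by $O(\varrho^2/r^2)$ such balls. \qed

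\section{Conclusions and outlook}

We have shown that on negatively curved Gevrey surfaces the Donnelly--Fefferman bound improves by the factor $\sqrt{\log\lambda}$ for all eigenfunctions. The tower is what removes any need for pinching. The two times $t_1$ and $t_*$ are read from the clock of the individual orbit, so both the shape of the packet and the size of the hole come out the same on fast and on slow orbits.

Three questions are left open. First, the exponent $1/2$ comes from the weight $\rho^2$ of a hole in the logarithmic integral, and we do not claim that it is optimal. An exponent larger than $1$ would improve B\'erard's bound on the multiplicities. Second, the proof does not cover general $C^\infty$ metrics. For these, Proposition \ref{pr:prop} is available only with errors $O(h^\infty)$, which leaves too few scales. Third, in higher dimensions a line in a stable leaf may miss all the holes, for instance inside a totally geodesic submanifold, and Lemma \ref{lem:tower} has no direct analogue.

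\section*{Appendix: Proof of Proposition \ref{pr:prop}}

Write $W_t=W_{z_t}$. We expand the coefficients of $P$ about the base point of $z_t$, in the variable $X$ on which $W_t$ acts. The terms of order $\sqrt h$ cancel by Hamilton's equations, and
\[
W_t^{-1}(ih\partial_t-P)W_t=ih\partial_t-c_t-hQ_t-\sum_{k=3}^{N+2}h^{k/2}H_{k}-R_t .
\]
Here $c_t$ is a real number, and $Q_t$ is the Weyl quantization of the quadratic Taylor term of $p$ at $z_t$. Each $H_k$ is a linear combination of products of at most $k$ of the operators $X_j,D_j$. By the Gevrey bounds, the moduli of its coefficients add up to at most $(CN^{\vartheta-1})^k$, and
\begin{equation}\label{rem}
|R_t\phi|\le\big(CN^{\vartheta-1}\sqrt h\,(1+|X|)\big)^{N+3}\sum_{|\nu|\le2}|D^\nu\phi| .
\end{equation}
For $\sqrt h|X|\le1$ this is Taylor's formula. For $\sqrt h|X|>1$ it follows by estimating the bounded coefficients and their Taylor polynomials separately.

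Let $M_t$ solve $i\partial_tM_t=Q_tM_t$ with $M_0=M_S$. It is a metaplectic operator for $S_t$, so $M_t^{-1}(X,D)M_t=S_t(X,D)$. Let $\Hh_m$ be the span of the Hermite functions of degree at most $m$. The operators $X_j,D_j$ map $\Hh_m$ to $\Hh_{m+1}$ with norm at most $C\sqrt{m+1}$. Hence, for any product $\Pi$ of $k\le2N$ of these operators,
\begin{equation}\label{moments}
\|\Pi M_tq\|_2\le\big(C\|S_t\|\sqrt N\big)^k\|q\|_2,\qquad q\in\Hh_{5N}.
\end{equation}
In particular $\widetilde H_k=M_t^{-1}H_kM_t$ maps $\Hh_m$ to $\Hh_{m+k}$. Its norm on $\Hh_{3N}$ is at most $\Lambda^k$, where $\Lambda=C\lambda^{1/20}$.

Put $q_0=g_0$, and for $1\le j\le N$ define $q_j$ by
\[
i\partial_tq_j=\sum_{l=1}^{j}\widetilde H_{l+2}\,q_{j-l},\qquad q_j(0)=0 .
\]
Since $l+2\le3l$ and $|T|\le L^2$, induction gives $q_j\in\Hh_{3j}$ and $\|q_j\|_2\le(2L^2\Lambda^3)^j$. As $2L^2\Lambda^3\sqrt h\le h^{1/4}$, the sum $q=\sum_{j\le N}h^{j/2}q_j$ has norm at most $2$. It satisfies
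\[
i\partial_tq-\sum_{l=1}^Nh^{l/2}\widetilde H_{l+2}\,q=-\sum_{l,j\le N,\ l+j>N}h^{(l+j)/2}\widetilde H_{l+2}\,q_j .
\]
The right side lies in $\Hh_{5N}$ and has norm at most $N^2h^{N/4}$. Set
\[
w_t=e^{-\frac ih\int_0^tc_s\,ds}\,W_tM_tq(t),\qquad\text{so that}\quad w_0=W_zM_Sg_0 .
\]
We now use (\ref{rem}), (\ref{moments}) and the inequality $\|\phi\|_1\le C\|(1+|X|^2)\phi\|_2$. On $|x_2|\ge Y+1$ we have $|X|\ge h^{-1/2}$. This gives
\[
\|(ih\partial_t-P)w_t\|_{L^1}+\|w_t\|_{L^1(|x_2|\ge Y+1)}\le\lambda^Ch^{N/4}\le e^{-N}.
\]
The operator $P$ is symmetric, and $(P-\frac12)u$ is supported in $|x_2|\ge Y+1$. Therefore the derivative of $e^{it/2h}\langle w_t,u\rangle$ is $O(\lambda^Ce^{-N})$, and
\[
\A(z,S)\le|\langle w_T,u\rangle|+\lambda^Ce^{-N}.
\]

Finally we expand $w_T$ in round packets:
\[
w_T=(2\pi h)^{-2}\int\langle w_T,W_{z'}g_0\rangle\,W_{z'}g_0\,dz' .
\]
The vector $W_T^{-1}W_{z'}g_0$ is a joint eigenvector of the two operators $X_j+iD_j$. One of its two eigenvalues has modulus at least $|z'-z_T|/\sqrt{2h}$. Moving the $N$-th power of the corresponding operator onto $M_Tq$ and using (\ref{moments}), we get
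\[
|\langle w_T,W_{z'}g_0\rangle|\le2\Big(\frac{C_2\|S_T\|\sqrt{hN}}{|z'-z_T|}\Big)^N .
\]
Since $\A(z')\le\lambda^C$ everywhere, the region $|z'-z_T|\ge3C_2\|S_T\|\sqrt{hN}$ contributes at most $\lambda^C3^{-N}$ to $\langle w_T,u\rangle$. The remaining region contributes at most $\lambda^C$ times the supremum of $\A(z')$ over it. \qed

\end{document}
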